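\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}

\title[The critical Sobolev equation for arbitrary norms]{The stress field without ellipticity and the critical Sobolev equation for arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the positive entire solutions of the critical anisotropic $p$-Laplace equation, $1<p<N$, for an arbitrary norm and with no assumption on their energy or growth: they are the Aubin--Talenti functions of the dual norm. The norm need not be smooth, strictly convex or even, so the orthotropic $p$-Laplacian and crystalline operators are covered. We also prove a Harnack inequality of Schoen type in the same generality. The main tool is a sharp local gradient estimate, derived from the div--curl identity for the stress field, whose constants do not depend on the ellipticity of the norm.
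\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the non-negative solutions of
\begin{equation}\label{eq}
-\Div Z=u^{p^*-1},\qquad Z\in\partial F(Du),\qquad F=\frac{H^p}{p},
\end{equation}
where $1<p<N$, $p^*=Np/(N-p)$ and $H$ is a \emph{gauge}, that is, a convex, positively $1$-homogeneous function on $\R^N$ which is positive off the origin. The field $Z$ is the \emph{stress field} of $u$. Problem \eqref{eq} is the Euler--Lagrange equation of the Sobolev inequality in which gradients are measured by $H$. If $H^\circ$ is the polar gauge, it is solved by the \emph{bubbles}
\begin{equation}\label{bubble}
U_{\lambda,x_0}(x)=\bigg(\frac{(N\beta^{p-1})^{1/p}\,\lambda^{1/(p-1)}}{\lambda^{p'}+H^\circ(x_0-x)^{p'}}\bigg)^{\frac{N-p}{p}},\qquad \beta=\frac{N-p}{p-1},
\end{equation}
with $\lambda>0$ and $x_0\in\R^N$. For every norm, Cordero-Erausquin, Nazaret and Villani \cite{CNV} identified the bubbles with the \emph{extremals} of the Sobolev inequality. Whether they are the only positive \emph{solutions} is a different question, whose history we now recall.

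Suppose first that $H$ is Euclidean. For $p=2$ the answer is positive, by Caffarelli, Gidas and Spruck \cite{CGS}. For $p\ne2$, solutions of finite energy were classified in \cite{DMMS,Sc,V1}. The energy assumption was removed for some values of $p$ in \cite{CMR,Ou,V2}, and recently for all $p$ by Zhang \cite{Zh}, who also obtained a Harnack inequality of Schoen type.

In the anisotropic case reflection methods are not available. Ciraolo, Figalli and Roncoroni \cite{CFR} classified the solutions of finite energy through an integral identity for the stress field; see also \cite{ACG}. The strongest result we know is due to Le \cite{Le}, who obtained the classification and the Harnack inequality without finite energy. These works assume that $H$ is at least $C^2$ off the origin and elliptic, so that the eigenvalues of $D^2F$ have bounded ratio. This rules out the orthotropic equation
\begin{equation}\label{ortho}
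-\sum_{i=1}^N\partial_i\big(|\partial_iu|^{p-2}\partial_iu\big)=u^{p^*-1},\qquad p\ne2,
\end{equation}
and every norm whose unit ball has a corner or a flat piece. To our knowledge the classification has been open in these cases, even for solutions of finite energy.

The obstruction is not only technical. Without ellipticity the linearized operator has no Harnack inequality or strong maximum principle to rely on. Moreover, the usual arguments end by showing that the derivative of a suitable stress field is a multiple of the identity, and for crystalline norms this can be false even for a bubble (Example \ref{excrystal}).

Our starting point is the approach of Guarnotta and Mosconi \cite{GM} to the regularity of the stress field $V$. They combine a localized div--curl identity, in which the cut-off function only meets $V$ and $\Div V$, with the fact that $DV$ is the product of a positive definite matrix and a symmetric one. A bound on the ellipticity ratio then gives $V\in W^{1,2}_\loc$. We will show that the part of this mechanism which survives when the ratio is unbounded is enough to settle the classification problem. We use the following notion of solution.

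\begin{definition}\label{def}
A non-negative $u\in W^{1,p}_\loc(\Omega)\cap L^\infty_\loc(\Omega)$ is a \emph{solution} of \eqref{eq} in $\Omega$ if there is a measurable field $Z$ such that $Z\in\partial F(Du)$ a.e. and $-\Div Z=u^{p^*-1}$ in the sense of distributions.
\end{definition}

\subsection{Main results}

The first statement is the classification.

\begin{theorem}[Theorem \ref{class}]\label{mainA}
Let $1<p<N$ and let $H$ be any gauge. Every solution $u\not\equiv0$ of \eqref{eq} in $\R^N$ is one of the bubbles \eqref{bubble}.
\end{theorem}

It rests on a local estimate.

\begin{theorem}[Theorem \ref{harnack}]\label{mainB}
Let $1<p<N$ and let $H$ be any gauge. There is $C=C(N,p,H)$ such that every solution of \eqref{eq} in $B_{3R}$ satisfies
\[
\Big(\sup_{B_R}u\Big)\Big(\inf_{B_{2R}}u\Big)^{p-1}\le C\,R^{p-N}.
\]
\end{theorem}

\begin{remark}\
\begin{itemize}
\item \emph{Assumptions on $H$.} Nothing is required beyond convexity, homogeneity and positivity. For smooth elliptic norms we obtain another proof of the classification in \cite{Le}.
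\item \emph{Assumptions on $u$.} No integrability, decay or global bound is assumed. Local boundedness is included in Definition \ref{def}, as in \cite{CMR}, for convenience. It follows from $u\in W^{1,p}_\loc$ by the usual iteration for critical growth (see \cite{GV,Se}).
\item \emph{Scope.} We treat the pure power in the whole space. The convex cones of \cite{CFR} and the monotone coefficients of \cite{Zh} are not considered.
\end{itemize}
\end{remark}

\subsection{Outline of the proofs}

After a normalization, the function $v=u^{-p/(N-p)}$ has a stress field $V$ obeying
\[
\Div V=NQ,\qquad Q=\frac{1+H(Dv/p')^p}{v},
\]
and $Q$ is constant on each bubble. This change of variables, the function $Q$ and the matrix $E=DV-QI$ belong to a line of work going back to Obata \cite{Ob} and Serrin and Zou \cite{SZ}, and they appear in \cite{CFR,Ou,Zh,Le}.

For a smooth norm, $E$ has the product structure exploited in \cite{GM}. Hence $\Tr E^2\ge0$, and the derivative of $Q$ \emph{along the stress field} is controlled, whatever the ellipticity ratio is. The other derivatives of $Q$ are out of control, but a second integration by parts removes them from the cut-off terms. We then test the div--curl identity with a high power of $(Q/\Phi(v)-1)_+$, for a suitable barrier $\Phi$. The outcome is that, if $v\ge1$ in a large ball and $v$ is close to $1$ at its center, then $Q\le1+o(1)$ in the mean on all much smaller concentric balls. This is a gradient bound in the spirit of \cite{CaGaSe}, and it is sharp on the bubble. It passes to arbitrary gauges by approximation, as does a monotonicity formula of the kind found in \cite{Co,AFM}. Integral identities with constants independent of the ellipticity were used to treat crystalline surface energies in \cite{DMMN}.

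Deriving a Harnack inequality by blow-up is a scheme due to Schoen (see \cite{LZ}), which is followed in the quasilinear setting in \cite{Zh,Le}. It leads to a limit with an isolated singularity, which in \cite{Le} is handled through an asymptotic expansion and the Pohozaev identity. We use instead the monotonicity formula, together with a unique continuation property for solutions obeying the sharp gradient bound. The latter needs only a balance of fluxes and Gronwall's lemma.

\subsection{Structure of the paper}

Section \ref{prel} contains the normalization, some standard estimates and the unique continuation lemma. In Section \ref{grad} we prove the gradient estimate, first for smooth norms and then in general, and discuss two examples. Section \ref{appl} applies it to the Harnack inequality and to the classification.

\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item[-] We write $\rho(x)=H^\circ(x)=\sup\{x\cdot\xi:H(\xi)\le1\}$ and $W_r=\{\rho<r\}$. Euclidean balls are denoted by $B_r$, and $p'=p/(p-1)$.
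\item[-] The matrix $DV$ has entries $\partial_jV_i$, and $M^t$ is the transpose of $M$.
\item[-] For $\varphi\in L^1_\loc$ we set $[\varphi](r)=\frac{d}{dr}\int_{W_r}\varphi\,dx$, which is defined for a.e. $r$.
\end{itemize}

\section{Preliminaries}\label{prel}

\subsection{Normalization and standard estimates}

Recall that $Z\in\partial F(\xi)$ if and only if $Z\cdot\xi=H(\xi)^p=H^\circ(Z)^{p'}$, and that $\partial F(t\xi)=t^{p-1}\partial F(\xi)$ for $t>0$. Almost everywhere one has $H(D\rho)=1$ and $x\cdot D\rho=\rho$, hence $x/\rho\in\partial F(D\rho)$. If $H(Dw)\le1$ a.e. in $W_r$, then $w\le w(0)+\rho$ there.

Replacing $u(x)$ by a constant multiple of $u(-x)$, we will work with
\begin{equation}\label{equ}
\Div Z=N\beta^{p-1}u^{p^*-1},\qquad Z\in\partial F(-Du).
\end{equation}
The Caccioppoli, H\"older and Harnack estimates of \cite{Se,Tr} only use the inequalities $-Z\cdot Du\ge c\,|Du|^p$ and $|Z|\le C\,|Du|^{p-1}$, so they apply here. In particular, solutions are continuous, and in a connected set they are either positive or identically zero. For a positive solution let
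\begin{equation}\label{defv}
v=u^{-\frac{p}{N-p}},\qquad V=\beta^{1-p}v^{N/p'}Z,\qquad h=H(Dv/p')^p,\qquad Q=\frac{1+h}{v}.
\end{equation}
Since $-Du=\beta\,v^{-N/p}Dv/p'$, we have $V\in\partial F(Dv/p')$, $V\cdot Dv=p'h$ and $H^\circ(V)=h^{1/p'}$. Equation \eqref{equ} becomes
\begin{equation}\label{eqv}
\Div\big(v^{-N/p'}V\big)=N\,v^{-N/p'-1},\qquad\text{or equivalently}\qquad \Div V=NQ .
\end{equation}
We call $v$ a solution of \eqref{eqv}. This problem is invariant under $v\mapsto\lambda^{-1}v(x_0+\lambda\,\cdot)$, and the bubbles correspond to the orbit of
\[
b=1+\rho^{p'},
\]
for which one can take $V=x$ and $Q=1$. We say that $v$ is \emph{$R$-admissible} if
\[
R\ge1,\qquad v\text{ solves \eqref{eqv} in }W_{4R},\qquad v\ge1\text{ in }W_{4R},\qquad v(0)\le2 .
\]

\begin{lemma}\label{lower}
Let $u>0$ solve \eqref{equ} near $\overline W_S$, with $S>1$, and let $m=\min_{\overline W_1}u$. Then $u\ge m\,(\rho^{-\beta}-S^{-\beta})$ in $W_S\setminus W_1$. In particular, there is $C_0=C_0(N,p,H)$ such that every $R$-admissible $v$ satisfies
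\begin{equation}\label{upper}
v\le C_0\,r^{p'}\quad\text{in }W_r,\qquad 1\le r\le 2R .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma=m(\rho^{-\beta}-S^{-\beta})$. The field $Z_\Gamma=(m\beta)^{p-1}x/\rho^N$ belongs to $\partial F(-D\Gamma)$ and is divergence free off the origin. The function $\varphi=(\Gamma-u)_+$ vanishes on the boundary of $W_S\setminus\overline W_1$. Integrating on this annulus, the monotonicity of $\partial F$ gives
\[
\int\varphi\,\Div Z\,dx=\int(Z_\Gamma-Z)\cdot D\varphi\,dx\le0 .
\]
As $\Div Z>0$, we get $\varphi=0$. If $v$ is $R$-admissible, then $u\le1$ and Harnack's inequality bounds $m$ from below. The choice $S=3R$ yields \eqref{upper}.
\end{proof}

Gradients of converging solutions need not converge strongly when $F$ is not strictly convex. Their norms do.

\begin{lemma}\label{compact}
Let the gauges $H_j$ converge to $H$ uniformly on the unit sphere, and let $F_j=H_j^p/p$. Suppose that $u_j\in W^{1,p}_\loc(\Omega)$, that $Z_j\in\partial F_j(-Du_j)$, and that $u_j$ and $g_j=\Div Z_j$ are bounded in $L^\infty_\loc(\Omega)$. Then, along a subsequence, $u_j\to u$ locally uniformly, $Z_j\rightharpoonup Z$ in $L^{p'}_\loc$, $Z\in\partial F(-Du)$ and
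\[
H_j(-Du_j)\to H(-Du)\qquad\text{in }L^p_\loc(\Omega).
\]
\end{lemma}

\begin{proof}
By the Caccioppoli and H\"older estimates we may assume that $u_j\to u$ locally uniformly and weakly in $W^{1,p}_\loc$. We may also assume that $Z_j\rightharpoonup Z$, that $g_j\rightharpoonup\Div Z$ weakly$^*$, and that $H_j(-Du_j)\rightharpoonup A$ in $L^p_\loc$. By convexity $A\ge H(-Du)$. For $0\le\varphi\in C_c^\infty(\Omega)$,
\[
\int\varphi\,H_j(-Du_j)^p=\int\varphi\,H_j^\circ(Z_j)^{p'}=\int u_j\,(\varphi\,g_j+Z_j\cdot D\varphi)\ \to\ I:=-\int\varphi\,Z\cdot Du .
\]
Young's inequality and lower semicontinuity give
\[
I\le\int\varphi\Big(\frac{H(-Du)^p}{p}+\frac{H^\circ(Z)^{p'}}{p'}\Big)\le\int\varphi\Big(\frac{A^p}{p}+\frac{H^\circ(Z)^{p'}}{p'}\Big)\le\frac Ip+\frac I{p'}=I .
\]
Hence $Z\in\partial F(-Du)$, $A=H(-Du)$ and $\int\varphi A^p=I$. Weak convergence and convergence of the norms imply strong convergence.
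\end{proof}

\subsection{Solutions obeying the sharp gradient bound}

If $G$ is a bounded field with bounded divergence in an annulus, testing with functions of $\rho$ shows that
\begin{equation}\label{gauss}
[G\cdot D\rho](r)-[G\cdot D\rho](r')=\int_{W_r\setminus W_{r'}}\Div G\,dx\qquad\text{for a.e. }r'<r .
\end{equation}
For $\kappa\in\{0,1\}$ and $t>0$ we let
\[
\omega(t)=t\,(\kappa+t^{p'})^{-N/p'},\qquad g(t)=N\kappa\,(\kappa+t^{p'})^{-N/p'-1}.
\]
Then $(t^{N-1}\omega)'=t^{N-1}g$, so that $\Div(\omega(\rho)\,x/\rho)=g(\rho)$ off the origin.

\begin{lemma}[Unique continuation]\label{uc}
Let $w\ge0$ be Lipschitz in $W_S$, with $H(Dw)\le1$. Suppose that in $\{w>0\}$ there is a field $T\in\partial F(Dw)$ such that
\[
\Div(\omega(w)\,T)=g(w).
\]
If $w=\rho$ near the origin, then $w=\rho$ in $W_S$.
\end{lemma}

\begin{proof}
Let $s$ be the largest radius such that $w=\rho$ in $W_s$, and assume $s<S$. We consider radii $r>s$ close to $s$, so that $w$ stays away from zero on $W_r\setminus W_s$. Set $a=H(Dw)$ and $d=\rho-w$. Then $0\le d\le C(r-s)$ in $W_r$ and $T\cdot D\rho\le a^{p-1}\le1$. Define the non-negative functions
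\[
A(r)=[d](r),\qquad I(r)=\int_s^rA,\qquad m(r)=[1-T\cdot D\rho](r).
\]
In $W_s$ we have $T\cdot D\rho=T\cdot Dw=1$. Thus \eqref{gauss} for $G=\omega(\rho)\,x/\rho-\omega(w)\,T$ gives
\[
\big[\omega(w)(1-T\cdot D\rho)\big](r)=\big[\omega(w)-\omega(\rho)\big](r)+\int_{W_r\setminus W_s}\big(g(\rho)-g(w)\big)\,dx,
\]
and therefore
\begin{equation}\label{uc1}
m(r)\le C\,\big(A(r)+I(r)\big).
\end{equation}
Next observe that
\[
T\cdot Dd=T\cdot D\rho-a^p\le1-a\le C\,(1-a^{p-1})\le C\,(1-T\cdot D\rho),
\]
where the first inequality follows from $a^{p-1}-a^p\le1-a$. By \eqref{gauss} for $G=d\,\omega(w)\,T$ and by \eqref{uc1},
\[
\big[d\,\omega(w)\,T\cdot D\rho\big](r)=\int_{W_r\setminus W_s}\big(\omega(w)\,T\cdot Dd+d\,g(w)\big)\,dx\le C\int_s^rm+C\,I(r)\le C\,I(r).
\]
The left-hand side is at least $c\,A(r)-C(r-s)\,m(r)$. Using \eqref{uc1} once more, we find $I'=A\le C\,I$ for a.e. $r$ near $s$. Hence $I$ vanishes near $s$, against the maximality of $s$.
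\end{proof}

\begin{lemma}\label{rigid}
Let $v$ solve \eqref{eqv} in $\R^N$, with $v\ge v(0)=1$ and $Q\le1$ a.e. Then $v=b$.
\end{lemma}

\begin{proof}
Let $\kappa=1$ and $w=(v-1)^{1/p'}$. The assumption reads $h\le v-1$. It gives $H^\circ(V)\le w$ and $H(D(v-1+\eps)^{1/p'})\le1$ for all $\eps>0$. Hence $w$ is Lipschitz, $H(Dw)\le1$ and $w\le\rho$.

The function $g$ is strictly decreasing, while $\omega$ is increasing on some interval $[0,s]$. For a.e. $r<s$, \eqref{eqv} and \eqref{gauss} yield
\[
\int_{W_r}g(w)\,dx=\big[v^{-N/p'}V\cdot D\rho\big](r)\le[\omega(w)](r)\le[\omega(\rho)](r)=\int_{W_r}g(\rho)\,dx .
\]
This forces $w=\rho$ in $W_s$. We conclude by Lemma \ref{uc} with $T=V/w$.
\end{proof}

\section{The sharp gradient estimate}\label{grad}

Throughout this section we use the exponents
\[
\gamma=\tfrac12\min\{1,\beta\},\qquad q=1+2(N-1)p',\qquad \alpha=\gamma/q .
\]
Note that $q>N\ge2$.

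\subsection{The smooth setting}

Here $H$ is \emph{regular}, meaning that off the origin it is smooth and $D^2F$ is positive definite. We fix $\Lambda$ such that $\Lambda^{-1}|\xi|\le H(\xi)\le\Lambda|\xi|$. We consider a positive $v\in C^1(\Omega)$ such that
\begin{equation}\label{smooth}
V=DF(Dv/p')\in W^{1,2}_\loc(\Omega),\qquad \Div V=NQ+e,\qquad e\in L^\infty_\loc(\Omega),
\end{equation}
with $h$ and $Q$ as in \eqref{defv}. Since $h=H^\circ(V)^{p'}$, both $h$ and $Q$ belong to $W^{1,2}_\loc$. We set
\[
E=DV-QI,\qquad d\mu=v^{1-N}dx,
\]
so that $\Tr E=e$. The next lemma retains the part of \cite[Lemma 3.1]{GM} which does not involve the ellipticity ratio, and adds a bound in the direction of $V$.

\begin{lemma}\label{point}
Almost everywhere in $\Omega$ it holds
\[
\Tr E^2\ge0,\qquad EV\cdot Dv=v\,V\cdot DQ,\qquad p'h\;EV\cdot DQ\ge v\,(V\cdot DQ)^2 .
\]
\end{lemma}

\begin{proof}
Almost everywhere on $\{V=0\}$ we have $E=-QI$, and the claims are trivial. In the open set $\{V\ne0\}$, the field $\xi=Dv/p'=(DF)^{-1}(V)$ is in $W^{1,2}_\loc$. Hence $DV=PS$, where $P=D^2F(\xi)$ is positive definite and $S=D\xi$ is symmetric. It follows that
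\[
E=PS',\qquad S'=S-QP^{-1}\ \text{symmetric},
\]
and $\Tr E^2=\Tr\,(P^{1/2}S'P^{1/2})^2\ge0$. By homogeneity $P\xi=(p-1)V$, so $Dh=p\,SV=(DV)^tDv$. Therefore
\[
v\,DQ=Dh-Q\,Dv=E^tDv=p\,S'V .
\]
This proves the second claim and shows that $EV=(v/p)\,P\,DQ$. The Cauchy--Schwarz inequality for $P$ gives
\[
EV\cdot DQ\ge\frac vp\,\frac{(P\xi\cdot DQ)^2}{P\xi\cdot\xi}=\frac{v\,(V\cdot DQ)^2}{p'h}.\qedhere
\]
\end{proof}

\begin{lemma}\label{ident}
For every compactly supported $\psi\in W^{1,2}(\Omega)\cap L^\infty(\Omega)$,
\[
\int\big(\psi\Tr E^2+EV\cdot D\psi\big)\,d\mu=\int e\,\Big(V\cdot D\psi+\psi\,\big(e+(N-1)(Q-p'h/v)\big)\Big)\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $X=DV$ and $\varphi=v^{1-N}\psi$. The div--curl identity (compare \cite[Lemma 2.2]{GM}) reads
\[
\int\varphi\,\big(\Tr X^2-(\Tr X)^2\big)\,dx=-\int\big(XV-(\Tr X)V\big)\cdot D\varphi\,dx .
\]
It is elementary for smooth fields, and it extends by mollification to $V\in W^{1,2}_\loc\cap L^\infty_\loc$. Insert $X=E+QI$ and use
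\[
\int Q\,V\cdot D\varphi\,dx=-\int\varphi\,\big(V\cdot DQ+NQ^2+Qe\big)\,dx .
\]
The terms in $Q^2$ cancel, leaving
\[
\int\varphi\,\big(\Tr E^2+(N-1)\,V\cdot DQ-e^2-(N-1)Qe\big)\,dx=-\int(EV-eV)\cdot D\varphi\,dx .
\]
Now $D\varphi=v^{1-N}\big(D\psi-(N-1)\,\psi\,Dv/v\big)$. By Lemma \ref{point} the terms in $V\cdot DQ$ cancel as well, and the claim follows from $V\cdot Dv=p'h$.
\end{proof}

In the next statement the sets $W_r$ only serve as domains. They may be defined by any gauge satisfying the same bounds with $\Lambda$.

\begin{proposition}\label{core}
Let $\delta\in(0,1)$ and $R\ge1$. Suppose that \eqref{smooth} holds near $\overline W_{2R}$ and that, for some constant $C_1$,
\[
v\ge\frac1{1+\delta/2}\ \text{ and }\ |e|\le\frac{\gamma}{2R}\ \text{ in }W_{2R},\qquad v\le C_1r^{p'}\ \text{ in }W_r\ \text{ for }1\le r\le2R .
\]
Then there is $C=C(N,p,\Lambda,C_1,\delta)$ such that
\begin{equation}\label{est}
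\bigg(\frac1{|W_r|}\int_{W_r}(Q-1-\delta)_+^q\,dx\bigg)^{1/q}\le C\Big(\frac rR\Big)^\alpha,\qquad 1\le r\le R .
\end{equation}
\end{proposition}

\begin{proof}
All constants below depend only on $N,p,\Lambda,C_1,\delta$.

\smallskip
\emph{Step 1} (The barrier).
Let $k=\gamma/p'$ and $L=2(N+\beta)/\delta$, and set
\[
\Phi(v)=1+\delta+R^{-\gamma}\int_{1/2}^vs^{k-1}\exp(L/s)\,ds,\qquad \sigma=\frac{Q}{\Phi(v)},\qquad t=\frac{v^{1/p'}}{R}.
\]
In $W_{2R}$ we have
\begin{equation}\label{phi}
\frac cR\le t\le C,\qquad 1+\delta\le\Phi\le1+\delta+C\,t^\gamma,\qquad t^\gamma\le v\,\Phi'\le C\,t^\gamma .
\end{equation}
Since $v\Phi''/\Phi'=k-1-L/v$ and $(N-1)p'-N=\beta$, \eqref{smooth} gives
\[
\Div\big(v^{2-N}\Phi'V\big)=v^{1-N}\Phi'\,\Big(N-(\beta-\gamma)\,h-p'L\,\frac hv+e\,v\Big).
\]
On $\{\sigma>1\}$ it holds $Q>1+\delta$, hence $h/v=Q-1/v\ge\delta/2$ and $p'Lh/v\ge N+\beta$. As $\beta-\gamma\ge\gamma$, the last bracket is at most $-\gamma(1+h)+ev\le-\gamma\,vQ/2$. Thus
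\begin{equation}\label{barrier}
-\Div\big(v^{2-N}\Phi'V\big)\ge\frac\gamma2\,v^{1-N}\,t^\gamma\sigma\qquad\text{on }\{\sigma>1\}.
\end{equation}
On the same set we also have
\begin{equation}\label{sizes}
\frac hv\le Q\le C\sigma,\qquad |V|\le C\,R\,t\,\sigma^{1/p'},\qquad |e|\le C\,t .
\end{equation}

\smallskip
\emph{Step 2} (Testing the identity).
Choose $\eta_0\in C_c^\infty(W_{2R};[0,1])$ equal to $1$ on $W_R$, with $R\,|D\eta_0|+R^2|D^2\eta_0|\le C$. Let
\[
\eta=\eta_0^K,\qquad K=2q+2p(q+2),\qquad \tau=(\sigma-1)_+,\qquad f=\tau^q,\qquad Y=V\cdot D\sigma .
\]
We write $f'=q\tau^{q-1}$, and we let $\tilde f=\tau^q+\frac{q}{q+1}\tau^{q+1}$. Then $D\tilde f=\sigma f'D\sigma$ and $\sigma f/2\le\tilde f\le\sigma f$. Apply Lemma \ref{ident} with $\psi=\eta f$ and drop $\Tr E^2\ge0$:
\begin{equation}\label{t0}
\int\eta f'\,EV\cdot D\sigma\,d\mu\le-\int f\,EV\cdot D\eta\,d\mu+C\int|e|\,\big(\eta f'|Y|+f|V||D\eta|+\eta\,\sigma f\big)\,d\mu .
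\end{equation}

We first bound the left-hand side from below. We have $\Phi\,D\sigma=DQ-\sigma\Phi'Dv$, and in particular $V\cdot DQ=\Phi Y+p'h\,\sigma\Phi'$. On $\{\sigma>1\}$, where $h\ge\delta v/2$, Lemma \ref{point} gives
\[
EV\cdot D\sigma\ge\frac{v}{p'h}\,(V\cdot DQ)\,Y=\frac{v\,\Phi}{p'h}\,Y^2+\sigma\,v\,\Phi'\,Y\ge\frac{Y^2}{p'\sigma}+\sigma\,v\,\Phi'\,Y .
\]
The last term contributes $\int\eta\,v^{2-N}\Phi'\,V\cdot D\tilde f\,dx$. Integrating it by parts and using \eqref{phi} and \eqref{barrier}, we obtain
\begin{equation}\label{t1}
\int\eta f'\,EV\cdot D\sigma\,d\mu\ge c\int\eta\,\Big(\frac{f'Y^2}{\sigma}+t^\gamma\sigma^2f\Big)\,d\mu-C\int\sigma f\,|V||D\eta|\,d\mu .
\end{equation}

The cut-off term in \eqref{t0} cannot be estimated pointwise, because $\Tr E^2$ does not control $|E|$ independently of the ellipticity. We write instead
\[
EV\cdot D\eta=V\cdot D(V\cdot D\eta)-D^2\eta\,V\cdot V-Q\,V\cdot D\eta
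\]
and integrate the first term by parts. Since
\[
\Div(v^{1-N}fV)=v^{1-N}\big(f'Y+f\,(NQ+e-(N-1)p'h/v)\big),
\]
we infer from \eqref{sizes} that
\begin{equation}\label{t2}
\Big|\int f\,EV\cdot D\eta\,d\mu\Big|\le C\int\Big(f\,|V|^2|D^2\eta|+|V||D\eta|\,\big(f'|Y|+\sigma f\big)\Big)\,d\mu .
\end{equation}
The only derivative of $\sigma$ left is $Y$. We combine \eqref{t0}--\eqref{t2} and absorb the terms containing $|Y|$ by Young's inequality, to get
\[
\int\eta\,t^\gamma\sigma^2f\,d\mu\le C\int\Big(f|V|^2|D^2\eta|+\sigma f\,\big(|V||D\eta|+|e|\eta\big)+\sigma f'\Big(\frac{|V|^2|D\eta|^2}{\eta}+e^2\eta\Big)\Big)\,d\mu .
\]
By \eqref{sizes}, $t\le C$ and $f\le\sigma\tau^{q-1}$, this implies
\begin{equation}\label{t3}
\int\eta_0^K\,t^\gamma\sigma^2\tau^q\,d\mu\le C_2\int\eta_0^{K-2}\,t\,\sigma^{2+1/p'}\tau^{q-1}\,d\mu .
\end{equation}

\smallskip
\emph{Step 3} (Absorption).
Both integrals in \eqref{t3} are finite. On $\{\sigma>1\}$ let $\theta=\eta_0^2\,\tau\,\sigma^{-1/p'}$. The part of the right-hand side where $\theta\ge2C_2\,t^{1-\gamma}$ is at most half of the left-hand side. At the remaining points $\theta\le C\,t^{1-\gamma}\le C$, and so
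\[
\eta_0^2\,\sigma^{1/p}=\eta_0^2\,(1+\tau)\,\sigma^{-1/p'}\le1+\theta\le C .
\]
There, by the choice of $K$ and $q$ and because $\gamma\le1/2$,
\[
\eta_0^{K-2}\,t\,\sigma^{2+1/p'}\tau^{q-1}\le C\,\theta^{q-1}\,\eta_0^{K-2q}\sigma^{q+2}\le C\,t^{(1-\gamma)(q-1)}\le C\,t^{(N-1)p'} .
\]
Since $t^{(N-1)p'}d\mu=R^{-N-\beta}dx$, we conclude that
\[
\int_{W_R}v^{1-N+k}\,\tau^q\,dx\le C\,R^{\gamma-\beta}.
\]
In $W_r$ we have $v^{1-N+k}\ge c\,r^{\gamma-\beta-N}$, so the mean of $\tau^q$ on $W_r$ is at most $C(r/R)^{\beta-\gamma}\le C(r/R)^\gamma$. Finally, \eqref{phi} gives $Q=\sigma\Phi\le1+\delta+C(r/R)^\gamma+C\tau$ in $W_r$, and \eqref{est} follows.
\end{proof}

\subsection{Arbitrary gauges}

We return to a general $H$. The constant in \eqref{est} does not see $D^2F$, so the estimate survives approximation.

\begin{theorem}\label{weak}
Let $H$ be any gauge and let $v$ be $R$-admissible.
\begin{enumerate}
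\item[(i)] For every $\delta\in(0,1)$, estimate \eqref{est} holds with $C=C(N,p,H,\delta)$.
\item[(ii)] Let $0<s\le R$, and let $\zeta\in C^1(0,\infty)$ be non-negative and vanish on $[v_1,\infty)$ for some $v_1<\min_{\partial W_s}v$. Then
\begin{equation}\label{mono}
\int_{W_s}(1-Q)\,v^{-N/p'}\Big(p'\zeta'(v)\,h+N\,\frac{\zeta(v)}{v}\Big)\,dx\ge0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u$ be the corresponding solution of \eqref{equ}. Put $G=N\beta^{p-1}u^{p^*-1}$ and $\Omega=W_{3R}$.

\smallskip
\emph{Step 1} (Approximating problems).
Choose regular gauges $H_j\to H$, by smoothing $H$ as in \cite[Theorem 3.4.1]{Sch} and adding $|\xi|/j$. Let $F_j=H_j^p/p$, and let $u_j$ be the minimizer in $u+W^{1,p}_0(\Omega)$ of
\[
J_j(w)=\int_\Omega\Big(F_j(-Dw)+\frac12(w-u)^2-G\,w\Big)\,dx .
\]
The quadratic term singles out $u$, since the Dirichlet problem for $F$ may have several solutions. By truncation, $0<\min_{\overline\Omega}u\le u_j\le\max_{\overline\Omega}(u+G)$. The field $Z_j=DF_j(-Du_j)$ satisfies
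\[
\Div Z_j=G+u-u_j\in L^\infty(\Omega).
\]
Hence $u_j\in C^1(\Omega)$ by \cite{DB,To}. The eigenvalues of $D^2F_j$ have bounded ratio, with a bound depending on $j$. By \cite[Theorem 3.3]{GM}, for such integrands the stress field of a local minimizer with bounded source belongs to $W^{1,2}_\loc$. Thus $Z_j\in W^{1,2}_\loc(\Omega)$.

\smallskip
\emph{Step 2} (Convergence).
Let $J$ be the functional above with $F$ in place of $F_j$. From \eqref{equ} and the definition of subgradient, $J(w)\ge J(u)+\frac12\|w-u\|_{L^2}^2$ for every competitor $w$. The inequality $J_j(u_j)\le J_j(u)$ shows that $Du_j$ is bounded in $L^p$, and then that $J(u_j)\le J(u)+o(1)$. So $u_j\to u$ in $L^2$. By Lemma \ref{compact} the convergence is locally uniform, and $H_j(-Du_j)\to H(-Du)$ in $L^p_\loc$.

Define $v_j,V_j,h_j,Q_j$ from $u_j,Z_j,H_j$ as in \eqref{defv}. They satisfy \eqref{smooth} with
\[
e_j=\beta^{1-p}\,v_j^{N/p'}\big(\Div Z_j-N\beta^{p-1}u_j^{p^*-1}\big).
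\]
On $\overline W_{2R}$ we have $v_j\to v$ and $e_j\to0$ uniformly, while $h_j\to h$ and $Q_j\to Q$ in $L^1$. In view of \eqref{upper}, Proposition \ref{core} applies for large $j$ with $C_1=2C_0$, and Fatou's lemma gives (i). It also shows that $Q_j$ is bounded in $L^q(W_R)$. Hence $Q_j\to Q$ and $h_j\to h$ in $L^2(W_R)$.

\smallskip
\emph{Step 3} (The monotonicity formula).
Let $\chi(t)=t^{-N/p'}\zeta(t)$ and $\Psi(t)=\int_t^\infty y^{N-2}\chi(y)\,dy\ge0$. For large $j$, the function $\psi$ equal to $\Psi(v_j)$ in $W_s$ and to zero outside has compact support in $W_s$. By Lemma \ref{point}, in $W_s$ we have
\[
v_j^{1-N}E_jV_j\cdot D\psi=-\chi(v_j)\,V_j\cdot DQ_j .
\]
Since $\Tr E_j^2\ge0$, Lemma \ref{ident} gives
\[
\int_{W_s}(1-Q_j)\,\Div\big(\chi(v_j)V_j\big)\,dx=\int_{W_s}\chi(v_j)\,V_j\cdot DQ_j\,dx\ge-o(1).
\]
Moreover,
\[
\Div\big(\chi(v_j)V_j\big)=v_j^{-N/p'}\big(p'\zeta'(v_j)\,h_j+\zeta(v_j)\,(N/v_j+e_j)\big),
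\]
and (ii) follows as $j\to\infty$.
\end{proof}

\subsection{Examples}

\begin{example}[Orthotropic structure]
For $H(\xi)=(\sum_i|\xi_i|^p)^{1/p}$, problem \eqref{eq} is \eqref{ortho}. If $p\ne2$, the ellipticity ratio blows up along the coordinate hyperplanes, so $F$ lies outside the class of \cite{GM}. By Theorem \ref{mainA}, the positive entire solutions are given by \eqref{bubble} with $H^\circ(x_0-x)^{p'}=\sum_i|x_i-x_{0,i}|^{p'}$.
\end{example}

\begin{example}[A crystalline norm]\label{excrystal}
Let $N\ge3$ and $H(\xi)=\sum_i|\xi_i|$, so that $\rho=\max_i|x_i|$. In the sector $\{x_1>\max_{i>1}|x_i|\}$ the bubble is $b=1+x_1^{p'}$, and
\[
\partial F(Db/p')=\{x_1\}\times[-x_1,x_1]^{N-1}.
\]
Let $G$ be a bounded, divergence free field with $G_1=0$ and compact support in the sector. For small $\eps$, the field $V=x+\eps G$ is a stress field of $b$ satisfying \eqref{eqv}. Thus $DV$ need not be a multiple of the identity, and $V$ need not even be a Sobolev field. This is why Theorem \ref{weak} is stated in terms of $v$ and $Q$ only.
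\end{example}

\section{Applications}\label{appl}

\subsection{A Harnack inequality of Schoen type}

We first show that, around an almost minimum point, $v$ grows like the bubble up to a fixed fraction of the size of the domain.

\begin{proposition}\label{blow}
There is $\eps=\eps(N,p,H)\in(0,1)$ with the following property. If $v$ is $R$-admissible, $R\ge1/\eps$ and $v(0)\le1+\eps$, then $v\ge b/2$ in $W_{\eps R}$.
\end{proposition}

\begin{proof}
Suppose that the claim fails for $\eps=1/k$, $k\ge2$, with solutions $v_k$ and radii $R_k\ge k$. Let $r_k$ be the largest radius such that $v_k\ge b/2$ in $W_{r_k}$. Then $1\le r_k\le R_k/k$, and $v_k=b/2$ at some point of $\partial W_{r_k}$. We pass to subsequences without further notice.

\smallskip
\emph{Step 1} (The core).
By \eqref{upper} and Lemma \ref{compact}, $v_k$ converges locally uniformly to an entire solution $v\ge v(0)=1$, and $Q_k\to Q$ in $L^1_\loc$. Theorem \ref{weak}(i) gives $Q\le1$, so $v=b$ and $Q=1$ by Lemma \ref{rigid}. In particular $r_k\to\infty$.

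On $W_{r_k}$ the function $v_k^{-N/p'-1}$ is dominated by $(b/2)^{-N/p'-1}\in L^1(\R^N)$. Therefore
\begin{equation}\label{mass}
\int_{W_{r_k}}(1-Q_k)_+\,v_k^{-N/p'-1}\,dx\to0 .
\end{equation}
We also record that
\begin{equation}\label{flux}
N\int_{\R^N}b^{-N/p'-1}\,dx=N|W_1|,
\end{equation}
as one sees by computing the flux of $b^{-N/p'}x$ at infinity.

\smallskip
\emph{Step 2} (Blow-down).
Let
\[
w_k(x)=\frac{v_k(r_kx)^{1/p'}}{r_k},\qquad a_k=H(Dw_k),\qquad T_k(x)=\big(v_k^{-1/p'}V_k\big)(r_kx)\in\partial F(Dw_k).
\]
Then
\begin{equation}\label{scaled}
Q_k(r_kx)=a_k^p+(r_kw_k)^{-p'},\qquad \Div\big(w_k^{1-N}T_k\big)=N\,r_k^{-p'}w_k^{-N-p'} .
\end{equation}
Since $r_k/R_k\to0$, Theorem \ref{weak}(i) with $r=r_k$ shows that $(a_k^p-1)_+\to0$ in $L^q(W_1)$. As $pq>N$, Morrey's embedding gives $w_k\to w$ uniformly on $\overline W_1$, with $w(0)=0$ and $a:=H(Dw)\le1$. Setting $s_*=2^{-1/p'}$, we thus have
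\begin{equation}\label{touch}
s_*\rho\le w\le\rho\ \text{ in }\overline W_1,\qquad w=s_*\ \text{ at some point of }\partial W_1 .
\end{equation}
The function $w_k^{-\beta}/\beta$ has stress field $w_k^{1-N}T_k$, whose divergence tends to zero locally uniformly in $W_1\setminus\{0\}$. By Lemma \ref{compact} there is $T\in\partial F(Dw)$ with
\begin{equation}\label{limiteq}
\Div\big(w^{1-N}T\big)=0\qquad\text{in }W_1\setminus\{0\},
\end{equation}
and $a_k\to a$ in $L^p_\loc(W_1\setminus\{0\})$. Since $a_k$ is bounded in $L^{pq}$ and $q>2$, the convergence also holds in $L^{2p}_\loc(W_1\setminus\{0\})$.

\smallskip
\emph{Step 3} (The limit is a cone near the origin).
Let $\zeta\in C^1([0,\infty))$ be non-increasing, equal to $1$ near $0$ and supported in $[0,s_*)$. Define $\Theta$ by
\[
\Theta'(t)=-t^{1-N}\zeta'(t)\ge0,\qquad\Theta(s_*)=0 .
\]
For large $k$, the functions $\Theta'(w_k)$ are supported in a fixed compact subset of $W_1\setminus\{0\}$. Test the equation in \eqref{scaled} with $\zeta(w_k)$ on $W_1$ and scale back the right-hand side:
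\[
\int_{W_1}\Theta'(w_k)\,a_k^p\,dx=N\int_{W_{r_k}}\zeta\big(v_k^{1/p'}/r_k\big)\,v_k^{-N/p'-1}\,dx .
\]
By dominated convergence and \eqref{flux},
\begin{equation}\label{one}
\int_{W_1}\Theta'(w)\,a^p\,dx=N|W_1| .
\end{equation}
Next apply \eqref{mono} to $v_k$, with $s=r_k$ and the function $v\mapsto\zeta(v^{1/p'}/r_k)$. It gives
\[
\int_{W_1}\big(1-Q_k(r_kx)\big)\,\Theta'(w_k)\,a_k^p\,dx\le N\int_{W_{r_k}}(1-Q_k)_+\,v_k^{-N/p'-1}\,dx .
\]
By \eqref{mass} and \eqref{scaled}, in the limit $\int_{W_1}\Theta'(w)\,(1-a^p)\,a^p\,dx\le0$. Since $a\le1$, we get $a\in\{0,1\}$ a.e. on $\{\Theta'(w)>0\}$. We may therefore replace $a^p$ by $a$ in \eqref{one}. Using $a\ge Dw\cdot x/\rho$ and $\Div(x/\rho)=(N-1)/\rho$, we find
\[
N|W_1|\ge\int_{W_1}D\Theta(w)\cdot\frac x\rho\,dx=-(N-1)\int_{W_1}\frac{\Theta(w)}{\rho}\,dx .
\]
With $\rho$ in place of $w$, a direct computation gives equality. Hence $\int_{W_1}(\Theta(\rho)-\Theta(w))/\rho\,dx\le0$. But $w\le\rho$ and $\Theta$ is non-decreasing, so $\Theta(w)=\Theta(\rho)$ in $W_1$. As $\zeta$ can be taken strictly decreasing on any compact subinterval of $(0,s_*)$, we conclude that $w=\rho$ in $W_{s_*}$.

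\smallskip
\emph{Step 4} (Conclusion).
By \eqref{limiteq}, Lemma \ref{uc} applies with $\kappa=0$ and gives $w=\rho$ in $\overline W_1$. This contradicts \eqref{touch}, because $s_*<1$.
\end{proof}

\begin{theorem}\label{harnack}
There is $C=C(N,p,H)$ such that every solution of \eqref{equ} in $B_{3R}$ satisfies
\[
\Big(\sup_{B_R}u\Big)\Big(\inf_{B_{2R}}u\Big)^{p-1}\le C\,R^{p-N}.
\]
\end{theorem}

\begin{proof}
We may assume $u>0$ and, by scaling, $R=1$. Let $\bar x$ minimize $(2-|x|)^{-p}v(x)$ in $B_2$, and set
\[
d=2-|\bar x|,\qquad M=\sup_{B_2}v .
\]
With $\eps$ as in Proposition \ref{blow}, define $\theta\in(0,1)$ by $(1-\theta)^{-p}=1+\eps$, and let $\lambda=(1-\theta)^pv(\bar x)$. By minimality, $v\ge\lambda$ in $B_{\theta d}(\bar x)$.

Fix $c_1>0$ such that $W_{4c_1}\subseteq B_\theta$, and put $\hat R=c_1d/\lambda$. The function $\hat v=\lambda^{-1}v(\bar x+\lambda\,\cdot)$ solves \eqref{eqv} in $W_{4\hat R}$, where $\hat v\ge1$, and $\hat v(0)=1+\eps$. If $\hat R\ge1/\eps$, Proposition \ref{blow} gives $M\ge\lambda\,(\eps\hat R)^{p'}/2$. If $\hat R<1/\eps$, then $M\ge\lambda\ge\eps c_1d$. In both cases
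\[
\lambda\,M^{p-1}\ge c\,d^p .
\]
For $x\in B_1$ we have $v(x)\ge(2-|x|)^{-p}v(x)\ge d^{-p}\lambda$. Therefore $(\inf_{B_1}v)\,M^{p-1}\ge c$, and we conclude by raising this inequality to the power $-(N-p)/p$.
\end{proof}

\subsection{Classification of entire solutions}

\begin{theorem}\label{class}
If $u\not\equiv0$ solves \eqref{equ} in $\R^N$, then $v=\lambda\,b\big((\cdot-x_0)/\lambda\big)$ for some $\lambda>0$ and $x_0\in\R^N$.
\end{theorem}

\begin{proof}
The solution is positive. Letting $S\to\infty$ in Lemma \ref{lower}, we get $\inf_{B_{2R}}u\ge c\,R^{-\beta}$ for large $R$. Since $\beta(p-1)=N-p$, Theorem \ref{harnack} shows that $u$ is bounded.

After a dilation and a translation we may assume that $\inf v=1$ and $v(0)\le1+\eps$. Then $v$ is $R$-admissible for all $R\ge1$, and Proposition \ref{blow} gives $v\ge b/2$ in $\R^N$. Hence $v$ attains its infimum, and after another translation $v(0)=1$. Letting $R\to\infty$ and then $\delta\to0$ in Theorem \ref{weak}(i), we obtain $Q\le1$ a.e. Lemma \ref{rigid} gives $v=b$.
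\end{proof}

Undoing the reflection and the normalization which led from \eqref{eq} to \eqref{equ}, Theorems \ref{harnack} and \ref{class} become Theorems \ref{mainB} and \ref{mainA}.

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo, L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{ACG} C. A. Antonini, G. Ciraolo, M. Gatti, \emph{On the anisotropic critical $p$-Laplace equation: classification, decomposition, and stability results}, arXiv:2604.13758.

\bibitem{CaGaSe} L. Caffarelli, N. Garofalo, F. Segala, \emph{A gradient bound for entire solutions of quasi-linear equations and its consequences}, Comm. Pure Appl. Math. 47 (1994).

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

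\bibitem{CMR} G. Catino, D. D. Monticelli, A. Roncoroni, \emph{On the critical $p$-Laplace equation}, Adv. Math. 433 (2023).

\bibitem{CFR} G. Ciraolo, A. Figalli, A. Roncoroni, \emph{Symmetry results for critical anisotropic $p$-Laplacian equations in convex cones}, Geom. Funct. Anal. 30 (2020).

\bibitem{Co} T. H. Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. 209 (2012).

\bibitem{CNV} D. Cordero-Erausquin, B. Nazaret, C. Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. 182 (2004).

\bibitem{DMMS} L. Damascelli, S. Merch\'an, L. Montoro, B. Sciunzi, \emph{Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\R^N$}, Adv. Math. 265 (2014).

\bibitem{DMMN} M. G. Delgadino, F. Maggi, C. Mihaila, R. Neumayer, \emph{Bubbling with $L^2$-almost constant mean curvature and an Alexandrov-type theorem for crystals}, Arch. Ration. Mech. Anal. 230 (2018).

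\bibitem{DB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983).

\bibitem{GM} U. Guarnotta, S. Mosconi, \emph{A general notion of uniform ellipticity and the regularity of the stress field for elliptic equations in divergence form}, Anal. PDE 16 (2023).

\bibitem{GV} M. Guedda, L. V\'eron, \emph{Quasilinear elliptic equations involving critical Sobolev exponents}, Nonlinear Anal. 13 (1989).

\bibitem{Le} P. Le, \emph{Critical anisotropic $p$-Laplace equations without finite energy: classification and a Schoen-type Harnack inequality}, arXiv:2610.00337.

\bibitem{LZ} Y. Y. Li, L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. 90 (2003).

\bibitem{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).

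\bibitem{Ou} Q. Ou, \emph{On the classification of entire solutions to the critical $p$-Laplace equation}, Math. Ann. 392 (2025).

\bibitem{Sch} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sc} B. Sciunzi, \emph{Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$}, Adv. Math. 291 (2016).

\bibitem{Se} J. Serrin, \emph{Local behavior of solutions of quasi-linear equations}, Acta Math. 111 (1964).

\bibitem{SZ} J. Serrin, H. Zou, \emph{Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. 189 (2002).

\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).

\bibitem{Tr} N. S. Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. 20 (1967).

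\bibitem{V1} J. V\'etois, \emph{A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations}, J. Differential Equations 260 (2016).

\bibitem{V2} J. V\'etois, \emph{A note on the classification of positive solutions to the critical $p$-Laplace equation in $\R^n$}, Adv. Nonlinear Stud. 24 (2024).

\bibitem{Zh} Y. R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113.

\end{thebibliography}

\end{document}
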